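\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\de{\delta}
\def\e{\epsilon}
\def\k{\kappa}
\def\l{\lambda}
\def\s{\sigma}
\def\vp{\varphi}
\newcommand{\La}{\Lambda}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Px}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
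\newcommand{\lp}{\lessapprox}

\begin{document}

\title[Fibonacci exponents for the coupled KPZ equation]{Fibonacci dynamical exponents for the coupled KPZ equation and its Funaki-Quastel approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the coupled KPZ equation with any number of components, distinct characteristic velocities, and coupling constants satisfying the trilinear condition. Nonlinear fluctuating hydrodynamics predicts that the dynamical exponent of each component is one of the Fibonacci ratios $2,\frac32,\frac53,\frac85,\dots$ or the golden ratio, according to an explicit rule. We prove this rule at fixed coupling, for the stationary equation on a large torus and uniformly in the Funaki-Quastel regularization. The proof combines a hypoelliptic estimate for the generator with a Bismut formula for the scalar KPZ equation which is effective at the KPZ scale.
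\end{abstract}

\maketitle

\section{Introduction}

The coupled KPZ equation is the system
\begin{align}\label{ckpz}
\dt h^\a=\tfrac12\dx^2h^\a-v_\a\dx h^\a+\tfrac12\sum_{\b,\g}\Gamma_{\a\b\g}\,\dx h^\b\dx h^\g+\xi^\a,\quad 1\le\a\le d,
\end{align}
where the $\xi^\a$ are independent space-time white noises. We work on the torus $\T_N=\R/N\Z$ with $N$ large, and make two assumptions throughout:
\begin{itemize}
\item the velocities $v_1,\dots,v_d$ are distinct (\emph{strict hyperbolicity});
\item $\Gamma_{\a\b\g}$ is symmetric in its three indices (the \emph{trilinear condition}).
\end{itemize}
The equation for $\dx h$ is the basic model of nonlinear fluctuating hydrodynamics. It describes the normal modes of a one-dimensional system with $d$ conserved quantities, such as an anharmonic chain or a multi-species lattice gas \cite{FSS,Sp}.

For $d\ge2$ there is in general no Cole-Hopf transform, and one needs an approximation whose invariant measure is known. Such an approximation was found for $d=1$ by Funaki and Quastel \cite{FQ}. Hoshino \cite{Ho} proved its convergence for general initial values, and Funaki and Hoshino \cite{FH} extended the theory to systems. Fix a real even $\vp\in C_0^\infty(\R)$ with $\vp(0)=1$, and let $\eta^\e$ have Fourier transform $\vp(\e\,\cdot)$, where $0<\e\le1$. The approximation convolves the noise in \eqref{ckpz} with $\eta^\e$ and the nonlinear term with $\eta^\e*\eta^\e$. Its slope is $\dx h=u*\eta^\e$, where
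\begin{align}\label{burgers}
\dt u^\a=\tfrac12\dx^2u^\a-v_\a\dx u^\a+\tfrac12\sum_{\b,\g}\Gamma_{\a\b\g}\,\dx\{(u^\b*\eta^\e)(u^\g*\eta^\e)\}*\eta^\e+\dx\xi^\a.
\end{align}
By the trilinear condition, \eqref{burgers} preserves the law $\mu$ of $d$ independent white noises on $\T_N$ with zero spatial mean. We always take the stationary solution. We write $\bar h$ for the height minus its spatial mean, which is not affected by renormalization constants.

The main question about \eqref{ckpz} is how fast each component relaxes in its own moving frame. The \emph{dynamical exponent} $z_\a$ is the number such that a wave of length $\ell$ in the component $\a$ lives for a time $\ell^{z_\a}$. Mode-coupling calculations of van Beijeren \cite{vB} and Spohn \cite{Sp} give $\frac32$ for the sound modes of an anharmonic chain and $\frac53$ for its heat mode. The golden ratio appears in the classification of two-component systems, see \cite{SS}. For general $d$, Popkov, Schadschneider, Schmidt and Sch\"utz \cite{PSSS} predicted that, with $I_\a=\{\b\,;\Gamma_{\a\b\b}\ne0\}$,
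\begin{align}\label{rule}
z_\a=\begin{cases}2,&I_\a=\emptyset,\\ \frac32,&\a\in I_\a,\\ \min_{\b\in I_\a}(1+1/z_\b),&\text{otherwise.}\end{cases}
\end{align}
The right-hand side is a contraction of $[\frac32,2]^d$, so \eqref{rule} has a unique solution there. From now on $z_\a$ denotes this solution. Following the minimizers from $\a$, one either stops in one of the first two cases or never stops. Hence $z_\a$ is a ratio $2,\frac32,\frac53,\frac85,\dots$ of consecutive Fibonacci numbers or is $\frac{1+\sqrt5}2$, and each of these values occurs for some $\Gamma$.

Few cases of this picture have been proved. The exponent $\frac32$ for $d=1$ is due to Bal\'azs, Quastel and Sepp\"al\"ainen \cite{BQS}. The step from $2$ to $\frac32$ is known for harmonic chains with conservative noise \cite{BGJ,JKO}, and a KPZ mode and a diffusive mode have been found in an integrable two-species model \cite{CGHS}. For vanishing nonlinearity, several particle systems converge to coupled or decoupled Burgers equations \cite{BFS,CGMO,DS}. At fixed coupling the resolvent method of \cite{LQSY} proves superdiffusivity, also with two conservation laws \cite{BG}, but its upper and lower exponents differ. We know of no nonlinear model for which the mode-coupling exponents $\frac53,\frac85,\dots$ or the golden ratio had been established.

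Our main result is that \eqref{rule} is correct for all $d$, $v$ and $\Gamma$ as above.

\begin{theo}\label{main}
For every $\de>0$ there exists $N_0=N_0(\de,v,\Gamma,\vp)$ such that
\[N^{-\de}\,t^{1/z_\a}\le\Ex\big|\bar h^\a(t,v_\a t)-\bar h^\a(0,0)\big|^2\le N^{\de}\,t^{1/z_\a}\]
for all $N\ge N_0$, $0<\e\le1$, $1\le\a\le d$ and $1\le t\le N^{1-\de}$.
\end{theo}

Thus, if $N=t^b$ with any fixed $b>1$, the height fluctuations along the characteristic have size $t^{1/(2z_\a)+o(1)}$. For example, let $d=2$ and $\Gamma_{222}=0$. If $\Gamma_{111}\Gamma_{211}\ne0$, the two growth exponents are $\frac13$ and $\frac3{10}$. If $\Gamma_{111}=0$ and $\Gamma_{122}\Gamma_{211}\ne0$, both are $1/(1+\sqrt5)$.

We deduce the theorem from bounds on the structure function. For $k\in\KK=\frac{2\pi}N\Z\setminus\{0\}$, put
\[u^\a_k=N^{-1/2}\int_{\T_N}e^{-ikx}u^\a(x)\,dx,\qquad C_\a(k,t)=e^{iv_\a kt}\,\Ex\big[u_k^\a(t)\overline{u_k^\a(0)}\big].\]
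The next statement says that $C_\a(k,t)$ stays near $1$ until the time $|k|^{-z_\a}$ and is small on average afterwards.

\begin{prop}\label{mainprop}
For every $\de>0$ there exists $N_0$ such that, for all $N\ge N_0$, $0<\e\le1$, $1\le\a\le d$ and $k\in\KK\cap[-1,1]$,
\begin{align}
1-\re C_\a(k,t)&\le N^\de(1+t)|k|^{z_\a},\quad0\le t\le N,\label{frozen}\\
\int_0^N|C_\a(k,t)|^2dt&\le N^\de|k|^{-z_\a}.\label{decay}
\end{align}
\end{prop}

\begin{rem}
Each $u_k^\a(t)$ is a standard complex Gaussian variable. Hence all these bounds pass to every limit in law as $\e\downarrow0$, that is, to the stationary solutions of the singular equation \eqref{ckpz}. We determine the exponents only. The predicted scaling functions are not obtained, and the proof does not cover equal velocities or non-symmetric $\Gamma$.
\end{rem}

The energy identity for the generator only shows that a wave number $k$ is damped at rate $k^2$. We prove that the generator in fact controls the larger rates $|k|^{z_\a}$ (Theorem \ref{hypo}). If it did not, there would be a fastest rate at which the failure is maximal. In a component without self-interaction, such a failure forces another one at a faster rate, and \eqref{rule} is exactly the condition under which nothing is lost in this step. A component with $\Gamma_{\a\a\a}\ne0$ is not perturbative at any scale. For it we prove an estimate for the scalar KPZ equation, by constructing a cheap change of the noise that erases a perturbation of the initial value. Tail bounds for the narrow wedge solution \cite{CG,CG2,CGH} enter only at this point.

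The plan of the paper is as follows. Section \ref{sec:gen} contains the notation and the basic properties of the generator. In Section \ref{sec:scalar} we derive the estimate for the scalar equation from a gradient bound. In Section \ref{sec:coupled} we treat the coupled equation and prove Proposition \ref{mainprop} and Theorem \ref{main}. The probabilistic part, namely the proof of the gradient bound, is Section \ref{sec:polymer}.

\section{Wiener chaos and the generator}\label{sec:gen}

Positive constants $C,c$ may change from line to line. They do not depend on $N$ or $\e$.

A \emph{particle} is a pair $(\a,k)$ with type $\a$ and wave number $k\in\KK$. A \emph{state} $\m$ is a finite multiset of particles, and its \emph{momentum} is the sum of its wave numbers. The normalized Wick monomials in the $u_k^\a$ form an orthonormal basis of the complex space $L^2(\mu)$, indexed by the states. We denote the coefficients of $f$ by $f(\m)$ and its $L^2(\mu)$ norm by $\|f\|$. A function $w$ of the state is identified with a multiplication operator, and for $w\ge0$ we put
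\[\|f\|_w^2=\sum_\m w(\m)|f(\m)|^2.\]
Let $\cN$ be the number of particles, $\Pi_n=1_{\{\cN\le n\}}$, and
\[S_\a(\m)=\sum_{k:(\a,k)\in\m}k^2,\qquad S=\sum_\a S_\a,\qquad V(\m)=\sum_{(\a,k)\in\m}v_\a k.\]
Note that $\cN\le N^2S$. The spaces $\cH^{\pm1}$ are defined by the weights $(1+S)^{\pm1}$.

If $\nabla$ is the $L^2(\T_N)$-gradient with respect to a primitive of $u$, then $\|f\|_S^2=\int|\nabla f|^2d\mu$. The operators $e^{-sS}$, $e^{-sS_\a}$ and $e^{-s\cN}$ are Ornstein-Uhlenbeck semigroups, so they contract every $L^p(\mu)$. Mehler's formula gives the pointwise bound
\begin{align}\label{mehler}
|\nabla e^{-sS}f|^2\le Cs^{-1}e^{-sS}|f|^2.
\end{align}

Let $a_{\a,k}=\partial/\partial u_k^\a$ be the annihilation operators, so that $u_k^\a=a^*_{\a,k}+a_{\a,-k}$. Insert this in the generator of \eqref{burgers}, as in \cite{GP2}. The term with three annihilation operators vanishes by the trilinear condition, and one obtains
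\begin{gather*}
L=-\tfrac12S-iV+A,\qquad A=A_+-A_+^*,\qquad A_+=\sum_{\a,\b,\g}A^{\a\b\g},\\
A^{\a\b\g}=\frac{\Gamma_{\a\b\g}}{2\sqrt N}\sum_{p+q=k}ik\,\vp(\e k)\vp(\e p)\vp(\e q)\,a^*_{\b,p}a^*_{\g,q}a_{\a,k},
\end{gather*}
where $k,p,q\in\KK$. A matrix element of $A^{\a\b\g}$ corresponds to a \emph{transition} $\m\to\m'$, in which a particle $(\a,k)$ is replaced by $(\b,p)$ and $(\g,q)$. For every transition $S(\m)\le2S(\m')$. In this section we also allow $\e=0$.

\begin{lemm}\label{basic}
If $g$ belongs to the $n$-th chaos, then
\begin{align}\label{vertex0}
|\la g,A_+f\ra|\le Cn^{3/4}\|f\|_S\|g\|^{1/2}\|g\|_S^{1/2}.
\end{align}
For $0<\nu\le1$ put $X_\nu=S(\nu+S^{3/4})^{-1/3}$. Then
\begin{align}\label{vertex1}
\|A_+f\|_{(\nu+S^{3/4})^{-1}}+\|A_+^*f\|_{(\nu+S^{3/4})^{-1}}\le C\log N\,\|(1+\cN)^{3/4}f\|_{X_\nu}.
\end{align}
\end{lemm}

\begin{proof}
We omit the types. The left-hand side of \eqref{vertex0} is at most
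\[CN^{-1/2}\sum_{k,p}|k|\,\|a_kf\|\,\|a_pa_{k-p}g\|.\]
Since $N^{-1}\sum_p(\k^2+p^2)^{-1}\le C/\k$ for every $\k>0$, the Cauchy-Schwarz inequality bounds this by $C\|f\|_S(n^2\k\|g\|^2+n\k^{-1}\|g\|_S^2)^{1/2}$. Optimizing in $\k$ gives \eqref{vertex0}.

Next restrict $f$ and $g$ to dyadic shells $S\sim s$ and $S\sim s'$, where $N^{-2}\le s\le4s'$. The bound \eqref{vertex0} becomes $Cn^{3/4}(s\sqrt{s'})^{1/2}\|f\|\|g\|$. With $b(s)=\nu+s^{3/4}$ we have
\[\frac{s\sqrt{s'}}{X_\nu(s)b(s')}\le\Big(\frac{b(s)}{b(s')}\Big)^{1/3},\qquad\frac{s\sqrt{s'}}{b(s)X_\nu(s')}\le C\Big(\frac s{s'}\Big)^{1/4}.\]
Schur's test over the shells gives \eqref{vertex1}.
\end{proof}

In particular $\Pi_nLf\in\cH^{-1}$ for $f\in\cH^1$ and every $n$. We understand $Lf$ in this sense.

In the next lemma, either $\e>0$, or $\e=0$ and $d=1$. In the latter case $u$ is the derivative of the Cole-Hopf solution. It is the limit in law of the stationary solutions of \eqref{burgers} as $\e\downarrow0$, see \cite{FQ,Ho} or \cite{GJ,GP1}. Let $P_t$ be the semigroup of $u$ and $G_\zeta=\int_0^\infty e^{-\zeta t}P_t\,dt$ for $\re\zeta>0$. The norm of $G_\zeta$ on $L^p(\mu)$ is at most $1/\re\zeta$. The adjoint semigroup is obtained by changing the signs of $v$ and $\Gamma$.

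\begin{lemm}\label{generator}
If $f\in\cH^1$ and $F=(\zeta-L)f\in\cH^{-1}$, then
\begin{align}\label{energy}
\re\la f,F\ra=\re\zeta\,\|f\|^2+\tfrac12\|f\|_S^2.
\end{align}
The operator $G_\zeta$ extends to a bounded map $\cH^{-1}\to\cH^1$, and $G_\zeta F$ is the unique solution of $(\zeta-L)f=F$ in $\cH^1$.
\end{lemm}

\begin{proof}
Arguments of this kind are known, cf.\ \cite{GP2,GPP}. Let $f_n$ be the chaos components of $f$ and pair the equation with $\Pi_nf$. The only contribution of $A$ to the real part comes from $\la f_{n+1},A_+f_n\ra$, which is $O_N(n^{3/4}\|f_n\|_S\|f_{n+1}\|_S)$ by \eqref{vertex0}. It tends to zero along a subsequence because $\sum_n\|f_n\|_S^2<\infty$. This proves \eqref{energy} and the uniqueness.

Let $\e>0$. Polynomials belong to the domains of the generator and of its adjoint. For a polynomial $\phi$ with mean zero, the It\^o trick \cite{GJ} gives $\Ex|\int_0^t\phi(u(s))ds|^2\le Ct\|\phi\|_{1/S}^2$, and the same for the reversed process. By duality $G_\zeta:L^2\to\cH^1$ is bounded uniformly in $\e$. Testing against polynomials shows that $G_\zeta F$ solves the equation. Both properties pass to the weak limit $\e\downarrow0$. Finally \eqref{energy} gives the extension to $\cH^{-1}$.
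\end{proof}

\section{Estimates for the scalar KPZ equation}\label{sec:scalar}

In this section $d=1$, $v=0$, $\e=0$ and $\Gamma\ne0$. It suffices to consider real functions. We fix $0<\de'<\frac1{20}$, put $K=N^{\de'}$, and assume that $N$ is large depending on $\de'$. The constants $C,c$ do not depend on $\de'$. Powers of $N$ in front of $e^{-cK}$ are absorbed without comment. The following gradient bound is proved in Section \ref{sec:polymer}.

\begin{prop}\label{gradient}
Let $K/N\le\nu\le1/K$, $t=2/\nu$, $\l\ge0$ and $g_0,\Psi\in L^4(\mu)$. Put $\Phi=e^{-S}\Psi$ and
\[\Xi=g_0(u(t))+\int_0^te^{-\l s}\Phi(u(s))\,ds,\qquad g(u(0))=\Ex[\Xi\,|\,u(0)].\]
Then
\[\|1_{\{S\le\nu^{4/3}\}}g\|_S^2\le K^C\big(\nu^{4/3}\Ex|\Xi-g(u(0))|^2+\nu^{-2}\|\Phi\|_S^2\big)+e^{-cK}\big(\|g_0\|_{L^4}^2+\|\Psi\|_{L^4}^2\big).\]
\end{prop}

We first deduce that the resolvent gains the weight $H=N^{-1}+S^{3/4}+S$.

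\begin{lemm}\label{resolvent}
If $g\in\cH^1\cap L^4$ and $\Phi=(N^{-1}-L)g\in\cH^{-1}$, then
\[\|g\|_H\le K^C\|\Phi\|_{1/H}+e^{-cK}\|g\|_{L^4}.\]
\end{lemm}

\begin{proof}
We claim that for $N^{-1}\le\l\le2$ and $F\in L^4$,
\begin{align}\label{kato}
\|G_\l F\|_H\le K^C\l^{-1/2}\|F\|+e^{-cK}\|F\|_{L^4}.
\end{align}
Put $f=G_\l F$. By \eqref{energy}, $\|f\|_{\l+S}^2\le2\l^{-1}\|F\|^2$. This takes care of the states with $S^{3/4}\le2K/N$ or $S^{3/4}\ge1/(2K)$. The other states are covered by $O(\log N)$ shells $Q=\{\nu/2<S^{3/4}\le\nu\}$ with $K/N\le\nu\le1/K$. For $t=2/\nu$ write $f=e^{-\l t}P_tf+f'$, where $\|f'\|\le(t\wedge\l^{-1})\|F\|$. The mean conditional variance of $\Xi=e^{-\l t}f(u(t))$ is at most
\[\|f\|^2-\|f-f'\|^2\le2t\l^{-1}\|F\|^2.\]
Proposition \ref{gradient} with $\Psi=0$ bounds $\|1_Q(f-f')\|$. Since also $\|f'\|^2\le t\l^{-1}\|F\|^2$, we get $\nu\|1_Qf\|^2\le K^C\l^{-1}\|F\|^2+e^{-cK}\|F\|_{L^4}^2$. Summing over the shells proves \eqref{kato}. The same bound holds for $G_\l^*$.

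Now let $\l_j=2^j/N$ for $0\le j\le n$, where $\l_n\in[1,2]$, and put
\[g_j=G_{\l_j}\Phi=g-(\l_j-\l_0)G_{\l_j}g.\]
Then $\|g_j\|_{L^4}\le2\|g\|_{L^4}$. From $\|g_j\|^2=\la G_{\l_j}^*g_j,\Phi\ra$ and \eqref{kato} we obtain
\[\|g_j\|\le K^C\l_j^{-1/2}\|\Phi\|_{1/H}+e^{-cK}\|g\|_{L^4}.\]
The resolvent identity gives $g_j-g_{j+1}=\l_jG_{\l_j}g_{j+1}$. So by \eqref{kato} each of these $O(\log N)$ differences satisfies the asserted bound. Finally $\|g_n\|_H\le C\|\Phi\|_{1/H}$ by \eqref{energy}.
\end{proof}

For the coupled equation we need a version in which sources on slow states count for less. Put
\[Y_\nu=\frac{1\wedge(\nu^{-4/3}S)}{\nu+S^{3/4}+S}.\]

\begin{theo}\label{scalar}
Let $0<\de<\frac1{20}$, $M=N^\de$ and $N\ge N_0(\de)$. For $M/N\le\nu\le1/M$ and $g\in\cH^1\cap L^4$,
\[\|\Pi_Mg\|_{X_\nu}\le M\big(\|\Pi_{M^2}g\|_S+\|\Pi_{M^2}Lg\|_{Y_\nu}\big)+N^{-1/\de}\big(\|g\|_S+\|g\|_{L^4}\big).\]
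\end{theo}

\begin{proof}
We may assume that $g$ has mean zero. Let $\l=1/N$ and $\de'\le\de$.

\emph{Step 1.} Assuming $\Phi=(\l-L)g\in\cH^{-1}$, we show that for $K/N\le\nu\le1/K$,
\begin{align}\label{obs}
\|g\|_{X_\nu}\le K^C\big(\|g\|_S+\|\Phi\|_{Y_\nu}\big)+e^{-cK}\|g\|_{L^4}.
\end{align}
The smoothed source $\Phi_0=e^{-\nu^{-4/3}S}\Phi$ satisfies
\begin{align}\label{split}
\nu^{-7/6}\|\Phi_0\|_S+\|\Phi-\Phi_0\|_{1/H}\le C\|\Phi\|_{Y_\nu},
\end{align}
as one checks separately on $\{S\le\nu^{4/3}\}$ and on its complement. To have an $L^4$ bound, we use instead $\Phi_1=e^{-\nu^{-4/3}S}\rho G_\rho\Phi$ with a large $\rho$. Indeed, $\rho G_\rho\Phi=\rho g-\rho(\rho-\l)G_\rho g$ has $L^4$ norm at most $2\rho\|g\|_{L^4}$. Moreover $\Phi_1-\Phi_0=e^{-\nu^{-4/3}S}LG_\rho\Phi$. By the dual form of \eqref{vertex1} with $\nu=1$, the bound $\cN\le N^2S$, and \eqref{energy},
\[\|\Phi_1-\Phi_0\|_{\cH^1}\le N^C\|G_\rho\Phi\|_{1+S^{3/4}}\le N^C\rho^{-1/8}\|\Phi\|_{\cH^{-1}}\le N^{C}\rho^{-1/8}\|\Phi\|_{Y_\nu}.\]
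Taking for $\rho$ a large fixed power of $N$, we get \eqref{split} with $\Phi_1$ in place of $\Phi_0$.

Let $g_1=G_\l\Phi_1$ and $g_2=g-g_1$. Both have $L^4$ norm at most $N^C\|g\|_{L^4}$. By Lemma \ref{resolvent}, $\|g_2\|_H$ is bounded by the right-hand side of \eqref{obs}. Hence so are $\|g_2\|_{X_\nu}$ and $\|g_1\|_S$. Apply Proposition \ref{gradient} with terminal function $e^{-\l t}g_1$ and source $\Phi_1$. Then $\Ex[\Xi\,|\,u(0)]=g_1(u(0))$, and $\Xi-g_1(u(0))$ is the integral of $e^{-\l s}$ against the Dynkin martingale of $g_1$. Its variance is at most $-2t\la g_1,Lg_1\ra=t\|g_1\|_S^2$. Therefore
\[\nu^{-1/6}\|1_{\{S\le\nu^{4/3}\}}g_1\|_S\le K^C\big(\|g_1\|_S+\nu^{-7/6}\|\Phi_1\|_S\big)+e^{-cK}\|g\|_{L^4}.\]
This proves \eqref{obs} with $1_{\{S\le\nu^{4/3}\}}g$ on the left. We apply this result with $\nu$ replaced by each $2^j\nu\le1/K$, and use $Y_{2^j\nu}\le Y_\nu$. On the remaining states $X_\nu\le KS$. Thus \eqref{obs} follows.

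\emph{Step 2.} We localize in $\cN$ by an exponential weight, in the manner of Combes and Thomas \cite{CT}. Apply \eqref{obs} to $wg$ with $w=e^{-\cN/M}$. We have $\|wg\|_{L^4}\le\|g\|_{L^4}$ and
\[Lw-wL=(1-e^{-1/M})A_+w-(1-e^{1/M})A_+^*w.\]
We use \eqref{vertex1}, separately for $\cN\le M^{7/6}$ and $\cN>M^{7/6}$, and the inequality $Y_\nu\le C\nu^{-2}X_\nu$. This gives
\[\|(Lw-wL)g\|_{Y_\nu}+\|\l wg\|_{Y_\nu}\le CM^{-1/8}\log N\,\|wg\|_{X_\nu}+e^{-cM^{1/6}}\|g\|_S.\]
Choose $\de'$ so small that the factor $K^C$ in \eqref{obs} is at most $M^{1/10}$. Then the term $\|wg\|_{X_\nu}$ is absorbed on the left of \eqref{obs}. It remains to note that $w\ge e^{-1}$ for $\cN\le M$, and that the states with $\cN>M^2$ contribute at most $e^{-cM}\|g\|_S$ to $\|wg\|_S+\|wLg\|_{Y_\nu}$.
\end{proof}

\begin{rem}\label{vector}
Up to a constant factor, Theorem \ref{scalar} also holds for functions $g=(g_j)$ with values in $\ell^2$. To see this, apply it to $\sum_j\zeta_jg_j$ with independent standard Gaussian variables $\zeta_j$, take the square, and average.
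\end{rem}

\section{The coupled KPZ equation}\label{sec:coupled}

We return to general $d$ and $0<\e\le1$. We will use the following consequences of \eqref{rule}: either $z_\a=2$ or $\frac32\le z_\a\le\frac53$, and $z_\a\le1+1/z_\b$ whenever $\Gamma_{\a\b\b}\ne0$. For $N^{-1}\le\l\le1$ and $\omega\in\R$, put
\begin{gather*}
T=V-\omega,\qquad\cL=\l-i\omega-L=\l+iT+\tfrac12S-A,\\
\La_\a=S_\a+S_\a^{z_\a/2},\qquad\La=\l+(|T|\wedge1)+\sum_\a\La_\a.
\end{gather*}

\begin{theo}\label{hypo}
For every $\de>0$ there exists $N_0$ such that the following holds for $N\ge N_0$ and all $\e,\l,\omega$ as above. If $f\in\cH^1\cap L^8$ is supported on states of one given momentum, then
\[\|\Pi_2f\|_\La\le N^\de\big(\|f\|_{\l+S}+\|\cL f\|_{1/\La}+N^{-3}\|f\|_{L^8}\big).\]
\end{theo}

We argue along sequences $N\to\infty$, on which all other data may depend. We write $x\lp y$ if $x\le N^{o(1)}y$, and call a sequence $M\ge1$ \emph{slow} if $M\lp1$.

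\subsection{Bounds on the interaction}

Let $f$ and $g$ be supported on states with a slow number of particles. The matrix element of a transition is then $\lp|k|N^{-1/2}$, and each $\m'$ is reached by $\lp1$ transitions. Consider any set of transitions and a weight $w'$. Define the \emph{cost} of a particle $(\a,k)$ of $\m$ as
\[\frac{k^2}N\sum\frac1{w'(\m')},\]
where the sum is over the transitions of the set that split this particle. By the Cauchy-Schwarz inequality, if all costs are $\lp w(\m)$, then the set contributes $\lp\|f\|_w\|g\|_{w'}$ to $|\la g,A_+f\ra|$.

Write $\a\Rightarrow\b$ if $\a\ne\b$, $\Gamma_{\a\b\b}\ne0$ and $z_\a=1+1/z_\b$. Fix a large constant $C_0$, and let $B^{\a\b}$ be the part of $A^{\a\b\b}$ with $|k|\le C_0\La(\m')$. Define $R$ by
\[A_+=\sum_\a A^{\a\a\a}+\sum_{\a\Rightarrow\b}B^{\a\b}+R.\]

\begin{lemm}\label{vertex}
For such $f,g$, for $\a\Rightarrow\b$ in \eqref{v2}, and for $0<\k\le1$,
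\begin{align}
|\la g,A^{\a\a\a}f\ra|&\lp\|f\|_{\La_\a}\|g\|_{\La_\a},\label{v1}\\
|\la g,B^{\a\b}f\ra|&\lp\|f\|_{\La_\a}\|g\|_{\La_\b}^{1/2}\|g\|_\La^{1/2},\label{v2}\\
|\la g,Rf\ra|+|\la g,R^*f\ra|&\lp\big(\k^{-1}\|f\|_S+\k^c\|f\|_\La\big)\|g\|_\La+\|f\|_\La\sum_{\b:z_\b=2}\|g\|_{\La_\b}.\label{v3}
\end{align}
Moreover $|\la g,Af\ra|\lp\|f\|_\La\|g\|_\La$. These bounds remain true if any set of transitions is deleted.
\end{lemm}

\begin{proof}
There are four kinds of transitions.

(a) $\a=\b=\g$. Then $z_\a=\frac32$. With $w'=\La_\a$ the cost is at most
\[Ck^2N^{-1}\sum_p(|k|+|p|)^{-3/2}\le C|k|^{3/2}.\]
This proves \eqref{v1}.

(b) $\b\ne\g$. Then $T(\m')$ is an affine function of $p$ with slope $v_\b-v_\g\ne0$. Since $\l\ge1/N$, the cost for $w'=\La$ is at most
\[k^2N^{-1}\sum_p\big(\l+(|T(\m')|\wedge1)+p^2\big)^{-1}\le Ck^2\log N.\]

(c) $\a\ne\b=\g$ and $|k|\le C_0\La(\m')$. With $w'=(\La_\b\La)^{1/2}$ the cost is at most
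\[Ck^2N^{-1}\sum_p(|k|+|p|)^{-z_\b/2}(|k|+|p|^{z_\b})^{-1/2}\lp|k|^{1+1/z_\b}\le\La_\a(\m).\]
This proves \eqref{v2}.

(d) $\a\ne\b=\g$ and $|k|>C_0\La(\m')$. Since $\La(\m')\ge p^2+q^2\ge k^2/2$, we have $|k|<1$ and $|T(\m')|\le|k|/C_0$. But $T(\m')-T(\m)=(v_\b-v_\a)k$, so $|T(\m)|\ge c|k|$ if $C_0$ is large. With $w'=\La_\b$ the cost is at most
\[k^2N^{-1}\sum_p(p^2+q^2)^{-1}\le C|k|\le C\La(\m).\]

Thus each kind contributes $\lp\|f\|_\La\|g\|_\La$. We turn to \eqref{v3}. If $|k|>\k$, both states of the transition satisfy $\La\le C\k^{-2}S$, which gives the term $\k^{-1}\|f\|_S\|g\|_\La$. Let $|k|\le\k$. In (b) we have $k^2\le\k^{1/3}\La_\a(\m)$ unless $z_\a=2$. A transition (c) belongs to $R$ only if $1+1/z_\b>z_\a$, and then its cost gains a power of $\k$. In (d) we have $|p|,|q|\le\k^{1/2}$, so that $p^2+q^2\le\k^{1/6}\La_\b(\m')$ unless $z_\b=2$. In the two exceptional cases, one of the two functions is measured by the weight $\La_\b=2S_\b$ of a component with $z_\b=2$. Such terms are also covered by \eqref{v3}.
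\end{proof}

\subsection{Proof of Theorem \ref{hypo}}

Suppose the theorem fails for some $\de$. Then there is a sequence along which the sum in parentheses equals $1$ and $\|\Pi_2f\|_\La>N^\de$. Any countable family of slow sequences is eventually dominated by a single slow sequence. Hence the maximum
\[\theta=\max_{M\text{ slow}}\ \limsup_{N\to\infty}\log_N\|\Pi_Mf\|_\La\]
is attained. We have $\de\le\theta\le\frac12$ because $\La\le CN(\l+S)$. After dividing $f$ by $N^\theta$, we have for every slow $M$
\begin{align}\label{normal}
\|\Pi_Mf\|_\La\lp1,\qquad\|f\|_{\l+S}+\|\cL f\|_{1/\La}\le N^{-\theta},\qquad\|f\|_{L^8}\le N^3.
\end{align}
Call a sequence of sets $Q$ of states \emph{heavy} if $\limsup\log_N\|1_Q\Pi_Mf\|_\La=0$ for some slow $M$, and \emph{light} otherwise. The set of all states is heavy, and a finite union of light sets is light.

From now on $c$ may depend on $\theta$. We use \eqref{v3} with $\k=N^{-\theta/2}$, so that its right-hand side is
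\begin{align}\label{v4}
\lp N^{-c}\|g\|_\La+\sum_{\b:z_\b=2}\|g\|_{\La_\b}.
\end{align}

\emph{Step 1. The fastest heavy rate.} For fixed $\iota>0$, the set
\[Q_1=\Big\{\l+\sum_\a\La_\a\le N^{-\iota}\La\Big\}\]
is light. Indeed, let $g=\operatorname{sgn}(T)1_{Q_1}\Pi_Mf$ with $M$ slow. Then $\|g\|_\La\lp1$ and $\|g\|_{\La_\a}\lp N^{-\iota/2}$ for all $\a$. Taking the imaginary part of $\la g,\cL f\ra$ and using \eqref{v1}, \eqref{v2} and \eqref{v4}, we get
\[\tfrac12\|1_{Q_1}\Pi_Mf\|_\La^2\le\la g,Tf\ra\le|\la g,\cL f\ra|+|\la g,Af\ra|\lp N^{-c}+N^{-\iota/4}.\]
By \eqref{normal}, the set $Q_2=\{\La\le N^\theta(\l+S)\}$ is light as well. Let $\iota\le\theta/4$. For a state outside $Q_1\cup Q_2$ there is an $\a$ with
\[S_\a^{z_\a/2}\ge cN^{-\iota}\La\ge cN^{3\theta/4}S_\a.\]
This forces $z_\a<2$ and $S_\a\le CN^{-3\theta}$, and hence $\La\le N^{-\theta}$.

Let $s_*$ be the infimum of the $s$ for which $\{\La\ge N^{-s}\}$ is heavy. Then $\theta\le s_*\le1$, and $\{|\log_N\La+s_*|\le\iota\}\setminus(Q_1\cup Q_2)$ is heavy for every small $\iota$. Let $\iota\downarrow0$ and pass to a diagonal subsequence. We find a component $\a$ with $z_\a<2$, a slow $M$, a number $\s=N^{-s_*+o(1)}$ and a set $Q$ such that
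\begin{align}\label{heavy}
\|1_Qf\|_\La=N^{o(1)},\qquad\text{and}\quad\cN\le M,\quad\La\le\s\lp S_\a^{z_\a/2}\quad\text{on }Q.
\end{align}
The sets $\{\La\ge N^\iota\s\}$ are light for every $\iota>0$. We show that \eqref{heavy} is impossible.

\emph{Step 2. The case $\Gamma_{\a\a\a}=0$.} By \eqref{rule} there is a $\b$ with $\a\Rightarrow\b$. Put $\s_1=\s^{1/z_\a}$ and $\s_2=\s_1^{1/z_\b}$. Each of the numbers $\s,\s_1,\s_2,1$ is smaller than the next by a power of $N$.

In each $\m\in Q$ choose a particle $(\a,k)$ with $|k|=N^{o(1)}\s_1$. Replace it by $(\b,p)$ and $(\b,k-p)$, for each $p\in\KK\cap[\s_2,2\s_2]$, and let $Q'$ be the set of the resulting states $\m'$. There are at least $cN\s_2$ choices of $p$, and $\La=N^{o(1)}\s_1$ on $Q'$. Any state containing one of the two new particles has $\La\ge c\s_1$. In particular these two particles can be recognized in $\m'$, so $(\m,p)\mapsto\m'$ is injective.

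Let $f'=1_{\{\La\le\sqrt{\s\s_1}\}}f$. A state in the support of $f'$ that is joined to $\m'$ by a transition, in either direction, contains neither of the new particles. It must therefore arise by merging them into one particle $(\g,k)$. Its value of $T$ is $T(\m)+(v_\g-v_\a)k$, which is too large unless $\g=\a$. So $(Af')(\m')$ consists of a single term, and $|(Af')(\m')|\ge c|k|N^{-1/2}|f(\m)|$. Since $\s_1\s_2=\s_1^{z_\a}=\s$, it follows that
\[\|1_{Q'}Af'\|_{1/\La}^2\ge N^{-o(1)}\s_1\s_2\|1_Qf\|^2\ge N^{-o(1)}.\]
On the other hand, $Af'=\cL(f-f')-\cL f$ on $Q'$. By Lemma \ref{vertex},
\[\|1_{Q'}Af'\|_{1/\La}\lp\|\Pi_{M+2}(f-f')\|_\La+N^{-\theta}.\]
This is bounded by a negative power of $N$, because $\{\La>\sqrt{\s\s_1}\}$ is light. We have a contradiction.

\emph{Step 3. The case $\Gamma_{\a\a\a}\ne0$.} Now $z_\a=\frac32$. Let $A^\circ$ be the operator $A^{\a\a\a}$ with $\e=0$. Then $L^\circ=-\frac12S_\a+A^\circ-A^{\circ*}$ is the generator of Section \ref{sec:scalar}, acting on the component $\a$. Let $\pi$ be the projection on the states that have the momentum of $f$, have at most $M$ particles of types other than $\a$, and satisfy $|T|\le\s$ and $\La_\b\le\s$ for all $\b\ne\a$. Once the momentum is given, these conditions involve only the particles of types other than $\a$. Hence $\pi$ commutes with $L^\circ$.

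The creation of two particles of type $\a$ by another component is too large to be treated as an error. We cancel it by a correction. For a large constant $C_1$, put
\[D=\sum_{\b\ne\a}\frac{\Gamma_{\b\a\a}}{\Gamma_{\a\a\a}}\sum_{|k|\le C_1\s}a^*_{\a,k}a_{\b,k},\qquad f^\flat=e^{-S_\a/\s^2}f,\qquad\tilde f=Df^\flat,\qquad g=\pi(f+\tilde f).\]
The commutator $B^\circ=A^\circ D-DA^\circ$ is exactly the part of $\sum_{\b\ne\a}A^{\b\a\a}$ with $|k|\le C_1\s$, taken with $\e=0$.

We regard $g$ as a function of $u^\a$ with values in the $L^2$ space of the other components. Its $L^4$ norm and $\|g\|_{S_\a}$ are at most $N^C$. This follows from \eqref{normal}, from $a^*_{\a,k}=u_k^\a-a_{\a,-k}$ and \eqref{mehler}, and from the bound $\sqrt{M+1}$ on the norm of $\pi a_{\b,k}$.

Fix a small $\iota>0$, and put $J=N^\iota$ and $\nu=J\s$. We apply Theorem \ref{scalar} and Remark \ref{vector} with $\de$ tending to zero so slowly that $N\ge N_0(\de)$ and $N^\de\ge M$. The result is
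\begin{align}\label{apply}
\|1_Qg\|_{X_\nu}\lp\|g\|_{S_\a}+\|L^\circ g\|_{Y_\nu}+N^{-1}.
\end{align}
Here $X_\nu$ and $Y_\nu$ are formed with $S_\a$. In \eqref{apply} and in the rest of this step, all norms are restricted to states with a slow number of particles.

From $\|f\|_{\La_\a}\lp1$ we get
\begin{align}\label{flat}
\|f-f^\flat\|^2\lp\s^{-3/2},\qquad\|f^\flat\|_{S_\a}^2\lp\s^{1/2},\qquad\|\tilde f\|_{S_\a}^2\lp\s^{1/3}.
\end{align}
For the last bound, note that $\Gamma_{\b\a\a}\ne0$ implies $z_\b\le\frac53$, so the particle converted by $D$ has $k^2\le C\s^{1/3}\La_\b$. Moreover, the restriction of $\tilde f$ to $\{S_\a\ge\s^{3/2}\}$ is smaller than any power of $N$ in the norm $\|\cdot\|_{1+S_\a}$. On $Q$ we have $S_\a=N^{o(1)}\s^{4/3}$, and thus $X_\nu=N^{o(1)}J^{-1/3}\s$. Therefore \eqref{heavy} and \eqref{apply} give
\begin{align}\label{goal}
J^{-1/6}\lp\|L^\circ g\|_{Y_\nu}+N^{-c}.
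\end{align}
Here and below $c$ does not depend on $\iota$.

Let $\|\cdot\|_-$ be the norm with weight $(\s+\La_\a)^{-1}$, and $\chi=1_{\{\La_\a>J^{4/5}\s\}}$. We always have $Y_\nu(\s+\La_\a)\le1$. Where $\chi=0$ we have $Y_\nu(\s+\La_\a)\le\nu^{-7/3}S_\a(\s+\La_\a)\le2J^{-7/15}$. By \eqref{vertex1} with $\nu=\s$ and by \eqref{flat},
\[\|L^\circ g\|_-\lp\|f\|_{\La_\a}+\s^{-1/6}\|\tilde f\|_{S_\a}\lp1.\]
Consequently $\|L^\circ g\|_{Y_\nu}\lp J^{-7/30}+\|\chi L^\circ g\|_-$. We claim that
\begin{align}\label{rough}
\|\chi L^\circ g\|_-\lp J^{-1/5}+N^{-c}.
\end{align}
For small $\iota$ this contradicts \eqref{goal} and completes the proof.

Put $\Delta=\l+iT+\frac12(S-S_\a)$ and $A'=A-A^\circ+A^{\circ*}-B^\circ$. Then
\[L^\circ(f+\tilde f)=-\cL f+\Delta f-B^\circ(f-f^\flat)+DA^\circ f^\flat-(\tfrac12S_\a+A^{\circ*})\tilde f-A'f.\]
We pair this with a function $\phi=\chi\pi\phi$ such that $\|\phi\|_{\La_\a}=1$. Such a function satisfies
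\[\|\phi\|_\La\le C,\qquad\s^{1/2}\|\phi\|\le J^{-2/5},\qquad\|\phi\|_{\La_\b}\le J^{-2/5}\quad(\b\ne\a).\]
The first two terms contribute $\lp N^{-\theta}+J^{-2/5}$. The cost of $B^\circ$ for $w'=\s+\La_\a$ is at most $C\s^{5/3}$, so the third term contributes $\lp\s^{1/12}$ by \eqref{flat}. Since $D$ only increases $\La_\a$, the fourth contributes $\lp\|A^\circ f^\flat\|_-\lp\s^{-1/6}\|f^\flat\|_{S_\a}\lp\s^{1/12}$. The fifth involves $\tilde f$ only on $\{S_\a\ge c\s^{4/3}\}$ and is negligible. The operator $A'$ consists of three groups of terms.

(i) The differences between the cutoffs $\e$ and $0$ in $A^\circ$, $A^{\circ*}$ and $B^\circ$. Their matrix elements carry an extra factor of size at most $C(1\wedge(|p|+|q|))$. With the square of this factor included, the cost for $w'=S$ is at most $Ck^2$. So the contribution is $\lp\|f\|_S\|\phi\|_S\lp N^{-\theta}$.

(ii) The transitions of $A^{\b\a\a}$ with $\b\ne\a$ and $|k|>C_1\s$. Here $|T(\m')|\le\s$, so $|T(\m)|\ge c|k|$ if $C_1$ is large. The cost for $w'=\La_\a$ is at most
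\[C|k|^{3/2}\le C\big(\k^{1/2}\La(\m)+\k^{-1/2}S(\m)\big).\]
So the contribution is $\lp N^{-c}$.

(iii) All other terms, which we estimate by Lemma \ref{vertex}. The parts of $R$ and $R^*$ give $\lp N^{-c}+J^{-2/5}$ by \eqref{v4}. For $\b\ne\a$, the operators $A^{\b\b\b}$, $(A^{\b\b\b})^*$ and $(B^{\b\g})^*$ give $\lp J^{-2/5}$. For $\g\ne\a$, the operator $B^{\b\g}$ gives $\lp J^{-1/5}$. Finally $\a\Rightarrow\g$ forces $z_\g=2$, so $(B^{\a\g})^*$ gives $\lp\|f\|_S^{1/2}\le N^{-\theta/2}$.

This proves \eqref{rough}, and hence Theorem \ref{hypo}.\qed

\subsection{Proofs of the main results}

\begin{proof}[Proof of Proposition \ref{mainprop}]
Let $F=\Pi_2F\in L^8$ have a given momentum and let $f=G_{\l-i\omega}F$. By translation invariance $f$ has the same momentum. By \eqref{energy}, $\|f\|_{\l+S}^2\le2\|\Pi_2f\|_\La\|F\|_{1/\La}$. So Theorem \ref{hypo} gives, uniformly in all parameters,
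\begin{align}\label{final}
\|f\|_{\l+S}\lp\|F\|_{1/\La}+N^{-3}\|f\|_{L^8}.
\end{align}
Let $\phi=u_k^\a$. By stationarity, $\la\phi,P_t\phi\ra=\int e^{-i\omega t}m(d\omega)$ for a probability measure $m$.

First take $F=\phi$ and $\l=1/N$. Then $\|F\|_{1/\La}^2\le|k|^{-z_\a}$ and $\|f\|_{L^8}\le CN$. By \eqref{energy} and \eqref{final},
\[\int_0^\infty e^{-t/N}|C_\a(k,t)|^2dt=\int\re\la\phi,G_{\l-i\omega}\phi\ra\,m(d\omega)\lp|k|^{-z_\a}.\]
This is \eqref{decay}.

Next take $\l=1/(t\vee1)$, $\omega=v_\a k$ and $F=\frac12k^2\phi-A_+\phi$. Then $f=\phi-\l G_{\l-i\omega}\phi$, so $\|f\|_{L^8}\le C$. The state of $\phi$ has $T=0$. Hence case (d) in the proof of Lemma \ref{vertex} does not occur, and the other three cases give $\|F\|_{1/\La}^2\lp|k|^{z_\a}$. Thus $\|f\|_{\l+S}^2\lp|k|^{z_\a}$. Applying \eqref{energy} to $\phi-f$, we find
\[\int\frac{(\omega'-\omega)^2}{\l^2+(\omega'-\omega)^2}\,m(d\omega')=\re\la\phi,f\ra=\|f\|^2+\frac1{2\l}\|\phi-f\|_S^2\lp\l^{-1}|k|^{z_\a}.\]
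Since $1-\cos(tx)\le4x^2/(\l^2+x^2)$, we obtain \eqref{frozen}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $D_k(t)=(1-\re C_\a(k,t))^{1/2}$. By translation invariance, the expectation in the theorem equals
\begin{align}\label{sum}
\frac2N\sum_{k\in\KK}\vp(\e k)^2k^{-2}D_k(t)^2.
\end{align}
By \eqref{frozen} this is $\lp\int_0^\infty k^{-2}(1\wedge tk^{z_\a})\,dk=Ct^{1/z_\a}$.

For the lower bound put $n=N^{\de/20}$, and use Proposition \ref{mainprop} with the factor $n$. Consider the $k$ with $n^{-3}\le t|k|^{z_\a}\le2n^{-3}$. By \eqref{decay} there is an $s\le n^5t\le N$ with $|C_\a(k,s)|\le\frac12$, so that $D_k(s)^2\ge\frac12$. By \eqref{frozen}, $D_k\le2/n$ on $[0,t]$. The function $D_k$ is subadditive, since it is a multiple of the $L^2$ norm of an increment of a stationary process. Hence $D_k(t)\ge n^{-5}/2$. These wave numbers contribute at least $cn^{-10}t^{1/z_\a}$ to \eqref{sum}.
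\end{proof}

\section{Directed polymers and the gradient bound}\label{sec:polymer}

We prove Proposition \ref{gradient}. We write the proof for $\Gamma=1$. The general case reduces to this by a rescaling of space, time and height, which changes only constants. Put
\[\tau=1/\nu\in[K,N/K],\qquad r=\tau^{2/3},\qquad\bar r=K^3r.\]
Note that $\bar r=o(N)$. We say that an event is \emph{likely} if its complement has probability at most $e^{-cK}$. An intersection of $N^C$ likely events is likely.

\subsection{Polymer measures}

Let $h_0$ be a primitive of $u(0)$, that is, a periodically extended Brownian bridge. Let $Z$ solve
\[\dt Z=\tfrac12\dx^2Z+Z\xi,\qquad Z(0)=e^{h_0}\]
on $\R$. If $\xi$ is the periodic extension of the noise on $\T_N$, then $u=\dx\log Z$. For comparison we also use the case where $\xi$ is a white noise on the line.

Let $\mathbf P_{s,y}$ be the polymer measure on continuous paths $\X:[0,s]\to\R$ with $\X_s=y$ and initial weight $e^{h_0(\X_0)}$. We use the following standard properties. See \cite{AKQ,AJRS} for the line; the construction is the same for periodic noise.
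\begin{itemize}
\item The $\mathbf P_{s,y}$ are the laws of one Markov process running backward in time, and they increase stochastically in $y$.
\item Given $h_0$, the mean of $Z(s,y)\mathbf P_{s,y}$ is $e^{h_0(\X_0)}$ times the law of a backward Brownian motion from $(s,y)$. On paths that stay in an interval, $Z(s,y)\mathbf P_{s,y}$ depends only on $h_0$ and the noise in that interval.
\item For bounded $\psi$ and bounded adapted $U$, the solution with noise $\xi-U$ and initial value $\psi e^{h_0}$ is $Z(s,y)\mathbf E_{s,y}[\psi(\X_0)\exp(-\int_0^sU(s',\X_{s'})ds')]$.
\end{itemize}

On the line, let $\mathcal Z(x,y)$ be the fundamental solution from $(0,x)$ to $(\tau,y)$, let $p_\tau$ be the heat kernel, and put
\[\cA(x,y)=\tau^{-1/3}\Big(\log\frac{\mathcal Z(rx,ry)}{p_\tau(rx-ry)}+\frac\tau{24}\Big).\]
The law of $\cA$ is invariant under separate shifts of $x$ and $y$ and under their exchange, and $\mathcal Z$ is totally positive \cite{AJRS}. Uniformly in large $\tau$, for $s\ge s_0$ and $0<\ell\le1$,
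\begin{gather}
\Px(|\cA(0,0)|>s)\le e^{-cs},\qquad\Px(\cA(0,0)<-s)\ge e^{-Cs^3},\label{tails}\\
\Px\Big(\sup_{0\le y\le\ell}|\cA(0,y)-\cA(0,0)|>s\sqrt\ell\Big)\le e^{-cs}.\label{modulus}
\end{gather}
The two bounds on the lower tail follow from Theorem 1.1 of \cite{CG}, the upper tail is from \cite{CG2}, and \eqref{modulus} follows from Theorem 1.3 of \cite{CGH}.

By total positivity, $\cA(x,y)+xy$ has nonnegative rectangular increments. So the oscillation of $\cA$ on a square $O$ of side $\ell$ is at most a constant times the sum of $\ell^2$ and its oscillations along the four sides. Hence, after increasing $s_0$,
\begin{align}\label{osc}
\Px(\operatorname{osc}_O\cA>s\sqrt\ell)\le e^{-cs}.
\end{align}

\begin{lemm}\label{local}
Fix $y_0\in\R$. For either noise, it is likely that
\[\mathbf P_{s,y}\big(\sup|\X-y_0|>3\bar r\big)\le Ce^{-K}\quad\text{for all }s\le\tau\text{ and }|y-y_0|\le\bar r.\]
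\end{lemm}

\begin{proof}
We first show that for fixed $y$ it is likely that
\begin{align}\label{local1}
\mathbf P_{\tau,y}\big(\sup|\X-y|>\bar r\big)\le Ce^{-K}.
\end{align}
Consider the line and let $b\ge K$. By \eqref{tails} and \eqref{osc}, outside an event of probability $Ce^{-cb}$,
\[|\cA(x/r,y/r)|+\tau^{-1/3}|h_0(x)-h_0(y)|\le b(1+|x-y|/r)\quad\text{for all }x.\]
Integrating against $p_\tau$, we then get
\begin{align}\label{conc}
|\log Z(\tau,y)-h_0(y)+\tau/24|\le Cb^2\tau^{1/3}.
\end{align}
Let $[s,s']\subset[0,\tau]$ be a dyadic interval of length $2^{-j}\tau$, and $\vartheta=\pm2^{j/2}\tau^{-1/3}$. The Cameron-Martin formula for the path gives
\[Z(\tau,y)\,\mathbf E_{\tau,y}e^{\vartheta(\X_s-\X_{s'})}=e^{\tau^{1/3}/2}\,Z'(\tau,y+\vartheta(s'-s)).\]
Here $Z'$ has the same initial value as $Z$, and its noise is translated in space by a deterministic function of time. So $(h_0,Z')$ has the law of $(h_0,Z)$. We have $|\vartheta(s'-s)|\le r$, and we apply \eqref{conc} to both sides with $b=b_j=(j+1)K$. It is then likely that, for all $j$ and all these intervals,
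\[\mathbf E_{\tau,y}e^{\vartheta(\X_s-\X_{s'})}\le e^{Cb_j^2\tau^{1/3}},\quad\text{and thus}\quad\mathbf P_{\tau,y}\big(|\X_s-\X_{s'}|>2Cb_j^22^{-j/2}r\big)\le2e^{-b_j}.\]
Since $\sum_jb_j^22^{-j/2}\le CK^2$, chaining proves \eqref{local1} on the line.

For the periodic noise, take a white noise on the line that agrees with it on $[y-N/2,y+N/2]$. The two measures $Z(\tau,y)\mathbf P_{\tau,y}$ agree on the paths with $\sup|\X-y|\le N/3$. For both, the mass of the other paths has conditional mean at most $4e^{\max h_0-NK/18}$. It is likely that $\max h_0\le h_0(y)+N$ and, by \eqref{conc}, that $Z(\tau,y)\ge e^{h_0(y)-N}$ on the line. So it is likely that the two polymer measures are within $e^{-K}$ in total variation. This proves \eqref{local1} in the periodic case.

Finally use \eqref{local1} at $y_\pm=y_0\pm2\bar r$. Let $s\le\tau$ and $y\le y_0+\bar r$. By the Markov property and monotonicity,
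\[Ce^{-K}\ge\mathbf P_{\tau,y_+}(\X_s\ge y)\,\mathbf P_{s,y}(\sup\X>y_0+3\bar r),\]
and the first factor is at least $\frac12$. The other side is treated with $y_-$.
\end{proof}

\subsection{An adapted potential}

Divide $\T_N$ into intervals $I$ with lengths in $[r/2,r]$. Let $I^*$ be the interval of radius $3\bar r$ with the same center as $I$. We now construct a potential that has a small $L^2$ norm but is felt by every polymer.

\begin{lemm}\label{potential}
After adding independent white noises to the filtration, there is a bounded adapted $U\ge0$ on $[0,\tau]\times\T_N$ with the following properties. Almost surely $\int_0^\tau\int_IU^2\le K^C/r$ for every $I$. For the periodic noise, it is likely that
\[\sup_y\mathbf E_{\tau,y}\exp\Big(-\int_0^\tau U(s,\X_s)\,ds\Big)\le Ce^{-K}.\]
\end{lemm}

\begin{proof}
Fix $I$. In this proof, $\xi$ is a white noise on the line that agrees with the periodic noise on the period centered at $I$. Cover $r^{-1}(I^*\times I)$ by at most $K^C$ squares $O$ of side $K^{-6}$. By \eqref{tails} and \eqref{osc}, it is likely that $\inf_O\cA\ge-2K$. On the other hand, the event $\mathcal E=\{\sup_O\cA\le-3K\}$ has probability at least
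\[e^{-CK^3}-e^{-cK^4}\ge\tfrac12e^{-CK^3}.\]

We steer the noise into $\mathcal E$ by F\"ollmer's drift \cite{Fo}. Approximate $1_{\mathcal E}/\Px(\mathcal E)$ in $L^1$ by a probability density $\phi\le e^{CK^3}$ with $\Ex[\phi1_{\mathcal E^c}]\le e^{-K}$. We can take for $\phi$ a smooth function, bounded away from zero and with bounded derivatives, of finitely many integrals of $\xi$ against test functions. The drift of the Doob transform by $\phi$ is then bounded and Lipschitz, so its equation has a strong solution. That is, there is a bounded adapted $U_O$ such that $\xi-U_O$ has law $\phi\,d\Px$ and
\[\log\phi(\xi-U_O)=\tfrac12\|U_O\|^2-\int U_O\,d\xi,\]
where the norm is that of $L^2([0,\tau]\times\R)$. The left-hand side is at most $CK^3$, and $\exp(\frac12\int U_O\,d\xi-\frac18\|U_O\|^2)$ has mean $1$. Therefore $\Ex\exp(\|U_O\|^2/8)\le e^{CK^3}$, and it is likely that $\|U_O\|^2<K^4$. We switch $U_O$ off when its squared norm reaches $K^4$. It is still likely that $\xi-U_O\in\mathcal E$. So it is likely that replacing $\xi$ by $\xi-U_O$ multiplies $\mathcal Z$ by at most $e^{-K\tau^{1/3}}$, everywhere on $rO$.

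Put $U_I=1_{I^*}\sum_O|U_O|$, so that $\|U_I\|\le K^C$. By the Feynman-Kac formula, it is likely that for all $y\in I$ the polymer on the line satisfies
\[\mathbf E_{\tau,y}\Big[1_{\{\X\text{ stays in }I^*\}}\exp\Big(-\int_0^\tau U_I(s,\X_s)\,ds\Big)\Big]\le e^{-K\tau^{1/3}}.\]
By Jensen's inequality, the same expectation with $\tau^{-1/3}U_I$ in place of $U_I$ is at most $e^{-K}$. Conditionally on staying in $I^*$, the polymers for the two noises have the same law. By Lemma \ref{local}, it is likely that both leave $I^*$ with probability at most $Ce^{-K}$. Hence $U=\tau^{-1/3}\sum_IU_I$, regarded as a function on the torus, has the second property. The first holds because $\tau^{-2/3}=1/r$ and each $I$ meets at most $CK^3$ of the enlarged intervals.
\end{proof}

\subsection{Proof of Proposition \ref{gradient}}

We derive a Bismut formula \cite{Bi} by coupling with a change of measure, a method used in \cite{ATW}. By \eqref{mehler} and density, we may assume that $g_0$ and $\Psi$ are smooth functions of finitely many $u_k$, bounded together with their derivatives. Then so is $\Phi$.

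Let $\psi$ be a real trigonometric polynomial with wave numbers in $\KK\cap[-1/r,1/r]$ and $\int_{\T_N}\psi^2=1$. Then
\begin{align}\label{bernstein}
\sum_I\sup_I\psi^2\le C\int_{\T_N}\big(r^{-1}\psi^2+r(\dx\psi)^2\big)\le C/r.
\end{align}
Extend $U$ by zero after time $\tau$. Let $\varrho(s)$ be equal to $1$ on $[0,\tau]$ and decrease linearly to $0$ at $t=2\tau$. Put
\[\psi_s(y)=\mathbf E_{s,y}\Big[\psi(\X_0)\exp\Big(-\int_0^sU(s',\X_{s'})\,ds'\Big)\Big],\qquad W=(\varrho U-\varrho')\psi_s.\]
For small real $b$, define $\psi^b_s$ in the same way with $e^{b\psi}-1$ in place of $\psi$. Then $Z\psi^b_s$ solves the stochastic heat equation with noise $\xi-U$. Consequently $Z(1+\varrho\psi_s^b)$ starts from $e^{h_0+b\psi}$, coincides with $Z$ at time $t$, and solves the equation with noise $\xi-W^b$, where
\[W^b=\frac{(\varrho U-\varrho')\psi_s^b}{1+\varrho\psi_s^b}=bW+O(b^2)\]
uniformly. By Girsanov's theorem, the value of $g$ at the height $h_0+b\psi$ is the conditional mean, given $h_0$, of
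\[e^{\int W^bd\xi-\frac12\|W^b\|^2}\Big(g_0(u(t))+\int_0^te^{-\l s}\Phi\big(u(s)+\dx\log(1+\varrho\psi^b_s)\big)\,ds\Big).\]
Differentiating at $b=0$, we obtain
\begin{align}\label{bismut}
\partial_\psi g=\Ex\Big[(\Xi-g)\int W\,d\xi+\int_0^te^{-\l s}\varrho(s)\la\nabla\Phi(u(s)),\psi_s\ra_{L^2(\T_N)}\,ds\ \Big|\ h_0\Big].
\end{align}

We always have $|\psi_s|\le C$ and $\|W\|\le N^C$. Let $\mathcal G$ be the likely event on which the conclusions of Lemma \ref{potential} and of Lemma \ref{local}, at the centers of all $I$, hold. It does not depend on $\psi$. On $\mathcal G$,
\[\sup_I|\psi_s|\le\sup_{I^*}|\psi|+Ce^{-K}\quad(s\le\tau),\qquad\sup|\psi_s|\le Ce^{-K}\quad(s\ge\tau).\]
Together with \eqref{bernstein} and the bound on $U$, this shows that on $\mathcal G$
\[\int_{\T_N}\psi_s^2\le K^C,\qquad\|W\|^2\le K^Cr^{-2}=K^C\nu^{4/3}.\]
The Cauchy-Schwarz inequality in \eqref{bismut} now gives
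\[\sup_\psi|\partial_\psi g|^2\le\big(K^C+N^C\Px(\mathcal G^c|h_0)\big)\,\Ex\Big[\nu^{4/3}|\Xi-g|^2+t\int_0^t|\nabla\Phi(u(s))|^2ds\ \Big|\ h_0\Big].\]
We integrate over $h_0$. A state with $S\le\nu^{4/3}=r^{-2}$ has all its wave numbers in $[-1/r,1/r]$, so the mean of the left-hand side is at least $\|1_{\{S\le\nu^{4/3}\}}g\|_S^2$. On the right, the factor $K^C$ gives the main term of the proposition by stationarity. By the Cauchy-Schwarz inequality and \eqref{mehler}, the other term is at most $N^C\Px(\mathcal G^c)^{1/2}(\|g_0\|_{L^4}^2+\|\Psi\|_{L^4}^2)$. This completes the proof.\qed

\end{document}
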